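\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{ass}[thm]{Assumption}
\newtheorem{remark}[thm]{Remark}

\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\tr}{tr}
\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\A{{\mathcal A}}
\def\H{{\mathcal H}}
\def\K{{\mathcal K}}
\def\M{{\mathcal M}}
\def\N{{\mathcal N}}
\def\O{{\mathcal O}}
\def\T{{\mathcal T}}
\def\U{{\mathcal U}}
\def\eps{\varepsilon}

\begin{document}

\title{Trees of lines and curves with prescribed moduli on $K3$ surfaces}
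\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study which curves occur as normalizations of curves on $K3$ surfaces. We prove that \emph{every} smooth curve of genus $2\leqslant g\leqslant 11$ does: it is birational to a complete intersection on a smooth quartic surface, and to a hyperplane section of a $K3$ surface of any sufficiently large genus. For arbitrary $g$, such normalizations are Zariski dense in every subvariety of $\M_g$ of dimension at least $2g-22$. Both bounds are sharp. The curves are obtained by lifting from positive characteristic a multiple cover of a line on the Fermat quartic, with trees of lines attached.
\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

Let $\K_p$ be the $19$--dimensional moduli space of pairs $(S,H)$, with $S$ a smooth, complex $K3$ surface and $H$ a primitive, ample line bundle with $H^2=2p-2$. An integral curve on $S$ is \emph{immersed} if its normalization map is unramified. For $m\geqslant 1$ and $g\geqslant 2$, let $\U_{p,m,g}$ be the space of immersed curves of geometric genus $g$ in $|mH|$, with $(S,H)$ varying in $\K_p$. Its components have dimension $19+g$, and the nodal curves form an open subset, the \emph{universal Severi variety}. Normalization defines the \emph{moduli map}
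\[
\psi_{p,m,g}:\U_{p,m,g}\longrightarrow \M_g .
\]
Its image has expected codimension $\max\{0,2g-22\}$.

The rank of this map has been much studied. By work of Mori and Mukai \cite{MM,Mu}, the general curve of genus $g$ embeds in a $K3$ surface exactly when $g\leqslant 9$ or $g=11$. Flamini, Knutsen, Pacienza and Sernesi \cite{FKPS} showed that genus $10$ ceases to be an exception once a node is allowed. Ciliberto, Flamini, Galati and Knutsen \cite{CFGK1,CFGK2} and, for generic finiteness, Kemeny \cite{Ke} proved that the moduli map has maximal rank on some component of the universal Severi variety, apart from a few pairs $(m,g)$. Chen and Gounelas \cite{CG} found families of maximal variation on every projective $K3$ surface.

These results concern the general point of the image. They do not tell whether a given curve lies in it, or whether the image meets a given subvariety of $\M_g$. The maps are not proper, and a special curve might appear only in the limit, on a degenerate surface or as a multiple cover. We show that the dimension count is the only obstruction.

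\begin{thm}\label{thm:main}
There is an absolute constant $p_0$ with the following property. Let $g\geqslant 2$ and let $Z\subseteq\M_g$ be a non--empty, irreducible, locally closed subvariety with
\[
\dim (Z)\geqslant 2g-22 .
\]
Then the image of $\psi_{p,m,g}$ meets $Z$ for all but finitely many of the pairs $(p,m)$ with $m\geqslant 1$ and either $p=3$ or $p\geqslant p_0$. For $p=3$ the surface can be taken to be a smooth quartic in $\PP^3$.
\end{thm}

For $g\leqslant 11$ one may take $Z$ to be a point, and in any genus one may replace $Z$ by an open subset. This gives:

\begin{corollary}\label{cor:main}
{\rm (a)} Every smooth curve of genus $2\leqslant g\leqslant 11$ is the normalization of the intersection of a smooth quartic in $\PP^3$ with a surface of degree $m$, for all $m\gg0$. It is also the normalization of a member of $|H|$ for some $(S,H)\in\K_p$, for all $p\gg0$.

{\rm (b)} Normalizations of curves on smooth quartic surfaces are Zariski dense in every irreducible subvariety of $\M_g$ of dimension at least $2g-22$.
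\end{corollary}

Part (b) applies, for instance, to the hyperelliptic, the bielliptic and all the gonality loci, in every genus.

\begin{remark}
Normalizations of integral curves on projective $K3$ surfaces, immersed or not, fill a countable union of subvarieties of dimension at most $19+g$ (cf.\ \cite{DS}). For $g\geqslant 12$ this union misses a very general complete intersection in $\M_g$ of any dimension less than $2g-22$. Hence the bounds $11$ and $2g-22$ are sharp. We do not prove that the curves we construct are nodal, and we do not treat the finitely many $p<p_0$ other than $3$.
\end{remark}

The proof starts from a cover $h:C\to L_0$ of a line on the Fermat quartic, to which we attach long trees of lines. To first order, a smoothing of this map is a meromorphic $1$--form on $C$ whose residues are the periods of the trees. In the critical case $\dim(Z)=2g-22$, which includes that of a single curve of genus $11$, the first order equations are overdetermined by one. This is because only finitely many solutions are expected, so that there is no parameter left along which to degenerate. We therefore solve the first order equations modulo a prime $\ell$, where the trees can be given any periods we like. A second order computation shows that the trees can be arranged so that Hensel's lemma applies, and the resulting $\ell$--adic lift smooths all the nodes.

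Several ingredients have well known ancestors. Lifting reducible stable maps to $K3$ surfaces from finite fields is the method of Bogomolov--Hassett--Tschinkel \cite{BHT} and Li--Liedtke \cite{LL} for rational curves. The use of rational tails to remove obstructions is familiar from \cite{GHS}. Spectral curves appear as limits of curves on $K3$ surfaces in \cite{DEL}, and the pairing \eqref{eq:pairing} below is a version of the cubic of \cite{DM}.

In \S\ref{S:def} we develop the deformation theory, which ends with a lifting criterion (Proposition \ref{prop:lift}). In \S\ref{S:fermat} we verify the criterion on the Fermat quartic and prove Theorem \ref{thm:main}. The trees are constructed in \S\ref{S:tails}.

\subsubsection*{{\bf Terminology and conventions}}
We write $\T_Y$, $\Omega_Y$ and $\omega_Y$ for the tangent, cotangent and dualizing sheaves of $Y$ relative to the base ring. A ring in subscript denotes base change. A curve on a surface and its class are denoted by the same symbol. An \emph{immersion} is an unramified morphism.

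\section{Covers of a line with trees attached}\label{S:def}

In this section $\ell$ is an odd prime, $W=\ZZ_\ell$ and $k=\mathbb F_\ell$.

\subsection{The set--up}
We work under the following:

\begin{ass}\label{ass}
All the objects and points below are defined over $W$.

(i) $X\subset\PP^3_W$ is a smooth quartic and $\Lambda\subseteq\Pic(X)$ is a lattice of rank $20$ and discriminant prime to $\ell$, containing all lines that we use. We fix a line $L_0$ and a set $\Sigma\subset L_0$ of eight points, distinct modulo $\ell$.

(ii) $C$ is a smooth curve of genus $g\geqslant2$ and $h:C\to L_0$ is a simply ramified cover of degree $e\geqslant 3g$, \'etale over $\Sigma$. Its ramification divisor $P$ has degree $2e+2g-2$. We write $h^{-1}(\Sigma)=\{x_1,\dots,x_n\}$, with $n=8e$, and fix an affine coordinate $x$ on $L_0$ which is regular at the branch points.

(iii) $Z$ is a smooth $W$--scheme carrying a family of smooth curves, one of which is $C$, and the Kodaira--Spencer map is injective at $C_k$. We denote by $U\subseteq H^0(\omega_{C_k}^{\otimes 2})$ the annihilator of its image.
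\end{ass}

The intersection form on $\Lambda_W$ is unimodular, so the first Chern class identifies $\Lambda_W$ with $H^1(\Omega_X)$. We fix a generator $\omega$ of $H^0(\omega_X)$. By duality
\[
H^1(\T_X)=\Hom(\Lambda,W),
\]
and $\xi(\gamma)$ is the obstruction to extending the class $\gamma$ in the direction $\xi$. The universal deformation of $X_k$ has base $\Spf W[[s]]$, with $s=(s_1,\dots,s_{20})$ (see \cite{De}). We choose $s$ so that $X$ is given by $s=0$, and regard $s$ as an element of $\Hom(\Lambda,W[[s]])$ through the Kodaira--Spencer map along $s=0$.

\begin{definition}
(i) A \emph{tail} at $t\in\Sigma$ is a morphism $T\to X$, where $T$ is a nodal tree of smooth rational curves with a marked smooth point mapping to $t$. Each component is embedded as a line, and adjacent components map to lines which are distinct modulo $\ell$. The component carrying the marked point, called the \emph{root}, maps to a line distinct from $L_0$ modulo $\ell$.

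(ii) A \emph{branch} of $T$ is the union of a component and of all the components that it separates from the marked point. In particular $T$ is a branch. The class of a branch is the sum of its lines, counted with multiplicity.

(iii) Two tails at $t$ are \emph{twins} if they have the same class, their roots map to the same line, one root carries a single node, and the other carries a node at that same point and exactly one more.
\end{definition}

Choose tails $T_i$ at $h(x_i)$, of classes $\gamma_i$, and attach them to $C$ at the points $x_i$. We obtain
\[
f:\Gamma=C\cup T_1\cup\dots\cup T_n\longrightarrow X,\quad\text{of class}\quad \beta=eL_0+\sum\gamma_i .
\]
Set $\A:=H^0(\O_C(P))$ and define
\begin{equation}\label{eq:G}
G:\A\to\Lambda_W,\qquad G(A):=\sum_{i=1}^n A(x_i)\Big(\gamma_i+\frac18L_0\Big)=\tr_h(A)L_0+\sum_{i=1}^nA(x_i)\gamma_i .
\end{equation}
The last equality holds because $\tr_h(A)$ is regular on $L_0$, hence constant. Note that $G(1)=\beta$.

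The deformations of $(C_k,h_k)$ are parametrized by the values of $x$ at the ramification points. They map smoothly onto the deformations of $C_k$, since $H^1(h^*\T_{L_0})=0$. Hence those whose source lies in $Z$ form a smooth space $\H=\Spf W[[b]]$, where $b=0$ corresponds to $(C,h)$. The construction above makes sense over $\H$, and gives $f_b$, $\A_b$ and $G_b$.

\subsection{Obstructions}
Consider deformations of $f_k$ in which the source may vary and the deformation of the target is prescribed. Along a square zero extension, obstructions lie in $H^1$ of the normal sheaf $\N_f$, and liftings form a torsor under $H^0$ (see \cite{Il}). The map $f$ is an immersion off $P$, and contraction with $\omega$ gives
\[
0\longrightarrow\O_P\longrightarrow\N_f\longrightarrow\omega_\Gamma(-P)\longrightarrow0 .
\]
Thus two local liftings differ by a $1$--form, up to torsion along $P$. Since the tails are rational trees, we have
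\begin{equation}\label{eq:coh}
H^0(\omega_\Gamma(-P))=0\quad\text{and}\quad H^1(\N_f)=H^0(\O_\Gamma(P))^\vee=\A^\vee ,
\end{equation}
where $A\in\A$ is extended to $T_i$ by the constant $A(x_i)$. In particular $H^0(\N_f)$ is the tangent space to the deformations of $(C,h)$.

\begin{lemma}\label{lem:kur}
{\rm (i)} The deformations of $(X_k,f_k)$ whose source has stable model in $Z$ are pro--represented by $W[[b,s]]/(F)$, where $F$ is a vector of power series with values in $\A^\vee$ which computes the obstructions. In a trivialization of $\A_b$,
\[
F(b,s)\equiv s\circ G_b\mod (s)^2 .
\]

{\rm (ii)} The value at $1\in\A$ of the obstruction along a small extension $R'\to R$ depends only on $X_{R'}$ and $\beta$.
\end{lemma}

\begin{proof}
(i) There are no infinitesimal automorphisms. Since $H^0(\N_f)$ surjects onto $H^1(\T_C)$, any lifting can be corrected so that its stable model lies in $Z$. Hence, relative to $W[[s]]$, the tangent space is that of $\H$ and $\A_k^\vee$ is an obstruction space. This gives the presentation, and the family $f_b$ allows us to choose the coordinates so that $F(b,0)=0$. The linear term in $s$ is the obstruction to extending $f_b$ modulo $(s)^2$, which is the image of $f_b^*(s)\in H^1(f_b^*\T_X)$ in $\A_b^\vee$. Its value on $A$ is a sum over the components of the source. A component of $T_i$ mapping to $L$ contributes $A(x_i)s(L)$, and $C$ contributes $\tr_h(A)s(L_0)$. Now use \eqref{eq:G}.

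(ii) This is a form of semiregularity (cf.\ \cite{Bl}). The determinant of a two--term locally free resolution of $f_{R*}\O$ defines a relative Cartier divisor $D_R$, with special fibre $D$ of class $\beta$. As $f$ is finite, $f_R$ lifts over each member of an affine cover of $X_{R'}$, and so does $D_R$. The differences of the liftings of $D_R$ form a cocycle in $\O_D(D)\simeq\omega_D$, whose image in $H^2(\O_{X_k})$ is the obstruction to extending $\O(D_R)$. This cocycle is the image, under the trace $f_*\omega_\Gamma\to\omega_D$, of the cocycle formed by the liftings of $f_R$. Indeed, it suffices to check this at general points of $D$, where the sheets of $f$ are graphs $v=v_j(u)$ and the divisor is $\prod(v-v_j(u))=0$. By duality, the value at $1$ of the obstruction is therefore the obstruction to extending $\O(D_R)$. This line bundle is determined by $\beta$, because $H^1(\O_X)=0$.
\end{proof}

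We will need an explicit description of a deformation of $f_k$ over $k[\eps]/(\eps^2)$, along a direction $\xi\in\Hom(\Lambda,k)$. Near a node, choose local coordinates $u,v$ on the deformed surface, such that the two lines are the axes modulo $\eps$ and $\omega=du\wedge dv$ at the origin. The deformed curve has an equation
\begin{equation}\label{eq:node}
uv=\eps\big(r+u\phi_1(u)+v\phi_2(v)\big).
\end{equation}
Its two sides are thus displaced from the axes by $1$--forms with at most simple poles and residues $r$ and $-r$. On a line $L$, a displacement with prescribed simple poles exists if and only if the residues add up to $-\xi(L)$; this fixes our sign conventions. Working inwards from the ends of the tails, we find:
\begin{equation}\label{eq:res}
\text{at the node where a branch $B$ is attached, the residue on the side facing $C$ is $\xi(B)$.}
\end{equation}

\subsection{Lifting to characteristic zero}
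Fix $\xi_0\in\Hom(\Lambda,W)$ and a form
\[
\lambda=\varphi\,dx\in H^0(C_k,h^*\omega_{L_0}(\Sigma)),\qquad r_i:=\Res_{x_i}\lambda .
\]
As a meromorphic $1$--form on $C_k$, it vanishes along $P$. We assume that
\begin{gather}
\text{the $r_i$ are pairwise distinct and $d\varphi$ has no zero on $P$;}\label{eq:c1}\\
\xi_0\big(\gamma_i+\tfrac18L_0\big)\equiv r_i\mod \ell,\quad\text{for } i=1,\dots,n;\label{eq:c2}\\
\xi_0(B)\not\equiv0\mod\ell,\quad\text{for every branch $B$ of every tail.}\label{eq:c3}
\end{gather}
By \eqref{eq:c2} and the residue theorem for $A\lambda$, we have $\xi_0\circ G\equiv0$ modulo $\ell$. Hence
\[
\Phi(b,\xi,\eps):=\eps^{-1}F(b,\eps\xi),
\]
which is a power series in $b$, $\xi-\xi_0$ and $\eps$, vanishes modulo $\ell$ at $o:=(0,\xi_0,0)$. The next two lemmas describe its differential at $o$ modulo $\ell$. Set
\[
\A_Z:=\Big\{A\in\A_k\ \Big|\ A-\frac{q}{dx\,d\varphi}\ \text{ is regular along $P$ for some } q\in U\Big\}.
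\]

\begin{lemma}\label{lem:first}
The annihilator in $\A_k$ of the partial derivatives of $\Phi$ at $o$ with respect to $b$ and $\xi$ is $\A_Z\cap\ker(G_k)$.
\end{lemma}

\begin{proof}
We have $\Phi(b,\xi,0)=\xi\circ G_b$, so $A$ kills the derivatives in $\xi$ if and only if $G_k(A)=0$.

Move the branch point $x(y)$ with velocity $\dot b_y$, for $y\in P$. Extend $A$ to the deformed cover and let $\dot A$ be its derivative at constant $x$. This rational function is regular off $P$, and $\dot A+\dot b_y\,dA/dx$ has at most a simple pole at $y$. By the residue theorem, the derivative of $\xi_0(G_b(A))$ is
\[
\sum_i r_i\dot A(x_i)=-\sum_{y\in P}\Res_y(\dot A\lambda)=\sum_{y\in P}\dot b_y\Res_y(\varphi\,dA)=-\sum_{y\in P}\dot b_y\Res_y(A\,d\varphi).
\]
The Kodaira--Spencer class of the deformation pairs with a quadratic differential $q$ to give $\pm\sum\dot b_y\Res_y(q/dx)$. So the expression above vanishes on the tangent space of $\H$ if and only if, for some $q\in U$, one has $\Res_y(A\,d\varphi)=\Res_y(q/dx)$ for all $y\in P$. By \eqref{eq:c1}, this means that $A\in\A_Z$.
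\end{proof}

\begin{lemma}\label{lem:second}
Let $A\in\A_Z\cap\ker(G_k)$, and assume that $dA$ does not vanish at $x_i$. Replacing $T_i$ by a twin $T_i'$ which also satisfies \eqref{eq:c3} changes the value of $\frac{\partial\Phi}{\partial\eps}(o)$ on $A$.
\end{lemma}

\begin{proof}
Let $X_2$ be the deformation $s=\eps\xi_0$ over $k[\eps]/(\eps^3)$, and $X_1$ its reduction modulo $\eps^2$. The value in question is $\mathrm{ob}(A)$, where $\mathrm{ob}$ is the obstruction to extending to $X_2$ a deformation $f_1:\Gamma_1\to X_1$ with stable model in $Z$. By Lemma \ref{lem:first}, it does not depend on the choice of $f_1$. We use primes for the objects built from $T_i'$, and set $\Gamma^\circ:=\Gamma_k-T_i=\Gamma_k'-T_i'$.

We first choose $f_1'$. Since $G'=G$, the map $f'_k$ deforms to $X_1$. On $\Gamma^\circ$, such a deformation differs from $f_1$ by a $1$--form which has no pole at $x_i$, by \eqref{eq:res}, and which is therefore zero, as in \eqref{eq:coh}. After correcting by torsion along $P$, we may assume that $f_1'=f_1$ on $\Gamma^\circ$. Take coordinates on $X_2$ at $h(x_i)$ as in \eqref{eq:node}, with $L_0$ as the $u$--axis. On the punctured disc of $C$ at $x_i$ we have $v=\eps(r/u+\phi_1(u))$. Hence a function near the node whose reduction vanishes on the tail restricts to an element of $k[\eps][[u]]/(\eps^2)$. This applies to a local coordinate of the stable model. So both stable models are obtained by filling in the puncture with the coordinate $u$. Thus they coincide, and that of $f_1'$ lies in $Z$.

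The equations \eqref{eq:node} of $f_1$ and $f_1'$ have the same $r=\xi_0(\gamma_i)\neq0$ and the same $\phi_1$. On the root, $f_1$ and $f_1'$ differ by a $1$--form which, by \eqref{eq:res} and \eqref{eq:c3}, is regular at the marked point and has exactly two poles, both simple. Such a form on $\PP^1$ has no zeros. Hence
\[
\phi_2(0)\neq\phi_2'(0).
\]

Let $V$ be the union of $T_i$ and of a small affine neighbourhood of $x_i$ in $C_k$, and define $V'$ likewise. The curves $\Gamma^\circ$, $V$ and $V'$ consist of an affine curve with rational trees attached, so the normal sheaves have no $H^1$ on them. We may therefore extend our maps to $X_2$ over each of them, using the same extension on $\Gamma^\circ$ for $f_1$ and $f_1'$. The extension over $V$ satisfies \eqref{eq:node} up to a regular term of order $\eps^2$. Solving for $v$ on the punctured disc, we get
\[
v=\eps\Big(\frac ru+\phi_1(u)\Big)+\eps^2\Big(\frac{r\phi_2(0)}{u^2}+O(u^{-1})\Big),
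\]
and similarly for $V'$. Computing with the covers $\{\Gamma^\circ,V\}$ and $\{\Gamma^\circ,V'\}$, we see that $\mathrm{ob}-\mathrm{ob}'$ is, up to sign, the functional $\Res_{x_i}(\,\cdot\;\eta)$ on $\A_k$, with
\[
\eta=\Big(\frac{r(\phi_2(0)-\phi_2'(0))}{u^2}+O(u^{-1})\Big)du .
\]
By Lemma \ref{lem:kur}(ii), $\eta$ has no residue. Hence $\Res_{x_i}(A\eta)=r(\phi_2(0)-\phi_2'(0))\frac{dA}{du}(x_i)\neq0$.
\end{proof}

The last condition we need is the following:
\begin{equation}\label{eq:c4}
\begin{array}{c}
\text{$\A_Z\cap\ker(G_k)$ is either zero, or spanned by the reduction}\\
\text{of some $A\in\A$ with $\xi_0(G(A))\not\equiv0\mod\ell^2$.}
\end{array}
\end{equation}
Putting everything together, we obtain the lifting criterion.

\begin{prop}\label{prop:lift}
Assume \eqref{eq:c1}--\eqref{eq:c4}, and that each $T_i$ has a twin satisfying \eqref{eq:c3}. Assume also that $\beta=m\beta_0$, where $\ell\nmid m$ and $\beta_0\in\Lambda$ is ample and primitive on $X_{\bar k}$. Then there are a $K3$ surface $S$ over $\QQ_\ell$ with a primitive polarization $H_S$ specializing to $\beta_0$, and a point $z\in Z(W)$, such that the generic fibre of $C_z$ is the normalization of an immersed curve in $|mH_S|$.
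\end{prop}

\begin{proof}
We claim that, possibly after replacing one tail by its twin, $\Phi$ has a zero $(b,\xi,\eps)$ over $W$, congruent to $o$ modulo $\ell$ and with $\eps\neq0$.

If $\A_Z\cap\ker(G_k)=0$, we take $\eps=\ell$ and solve for $b$ and $\xi$ by Lemma \ref{lem:first} and Hensel's lemma. Otherwise, let $A$ be as in \eqref{eq:c4}. Its reduction is not constant, since $G_k(1)=\beta\neq0$. It therefore has a simple pole, so its differential is non--zero and has at most $2g-2+2\deg(P)=4e+6g-6<n$ zeros. By Lemmas \ref{lem:first} and \ref{lem:second}, after changing at most one tail the full differential of $\Phi$ at $o$ is surjective. Hensel's lemma then gives a zero. If it had $\eps=0$, Taylor's formula and Lemma \ref{lem:first} would give
\[
0=\Phi(b,\xi,0)(A)\equiv\Phi(o)(A)=\xi_0(G(A))\mod\ell^2,
\]
against \eqref{eq:c4}. This proves the claim.

We thus have a formal deformation $\tilde f:\tilde\Gamma\to\tilde X$ over $W$. As in the proof of Lemma \ref{lem:kur}(ii), the class $\beta$ extends to $\tilde X$. So does $\beta_0$, because extensions of line bundles are unique, obstructions are additive and $\ell\nmid m$. By Grothendieck's existence theorem, $\tilde X$ and the finite map $\tilde f$ are algebraic. Let $(S,H_S)$ be the generic fibre.

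The smoothing parameter of a node of $\Gamma_k$ lies in the ideal $(s)$. At our point it is therefore $\eps$ times an element of $W$, whose reduction is the first order smoothing parameter in the direction $\xi_0$. This is non--zero by \eqref{eq:res} and \eqref{eq:c3}. Hence the generic fibre of $\tilde\Gamma$ is smooth, and equals that of its stable model $C_z$.

It remains to see that $\tilde f$ is an immersion of the generic fibre, birational onto its image. Near a point of $L_0-\Sigma$, take coordinates $u,v$ on the universal deformation of $X_k$, with $v=0$ defining $L_0$ for $s=0$. Near the smooth points of $\Gamma_k$ lying on components over $L_0$ we have, as above, $\tilde f^*v=\eps Y$, where $Y$ reduces to the first order displacement. Compare the displacement of $C_k$ with the pull--back of a displacement of $L_0$ having residue $-\xi_0(L_0)/8$ at each point of $\Sigma$. By \eqref{eq:res}, \eqref{eq:c2} and \eqref{eq:coh}, the difference is $\lambda$. So on $C_k$ we have
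\[
Y=h^*(\alpha_0)+h^*(\alpha_1)\,\varphi,
\]
with $\alpha_0,\alpha_1$ local functions on $L_0$ and $\alpha_1$ a unit.

By \eqref{eq:c1}, $dY$ has no zero on $P$. Hence the map of generic fibres is unramified at the points specializing to $P$. It is so at the others because $f_k$ is. Finally, let $a\in C(\bar k)$ be general. As the $r_i$ are distinct, $Y$ separates the points of $h^{-1}(h(a))$ and is not pulled back from $L_0$. So $Y(a)$ differs from the values of $Y$ at all other points of $\Gamma_{\bar k}$ over $h(a)$. Since $u$ is \'etale at $a$, a point of the generic fibre specializing to $a$ is the only preimage of its image.
\end{proof}

\section{The Fermat quartic}\label{S:fermat}

We now apply Proposition \ref{prop:lift} to the surface $X$ with equation $z_0^4+z_1^4+z_2^4+z_3^4=0$. It is smooth over $\ZZ[\zeta,1/2]$, with $\zeta$ a primitive eighth root of unity. We denote by $H$ its hyperplane class.

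\subsection{Lines and polarizations}\label{ss:lines}
The surface $X$ contains $48$ lines, indexed by odd residues $a,b$ modulo $8$:
\begin{gather*}
L^1_{a,b}:\ z_0=\zeta^az_1,\ z_2=\zeta^bz_3;\qquad L^2_{a,b}:\ z_0=\zeta^az_2,\ z_1=\zeta^bz_3;\\
L^3_{a,b}:\ z_0=\zeta^az_3,\ z_1=\zeta^bz_2 .
\end{gather*}
They generate a non--degenerate lattice $\Lambda$ of rank $20$ (see \cite{SSL}), on which we fix a norm $\|\cdot\|$. Each of the three families is cut out by four planes, so the sum of all lines is $12H$. Two lines of the same family meet if and only if they have the same $a$ or the same $b$. Moreover
\begin{gather*}
L^1_{a,b}\text{ meets }L^2_{a',b'}\iff a-b=a'-b',\qquad
L^1_{a,b}\text{ meets }L^3_{a',b'}\iff a+b=a'-b',\\
L^2_{a,b}\text{ meets }L^3_{a',b'}\iff a+b=a'+b'.
\end{gather*}
We call two lines \emph{adjacent} if they meet and belong to different families. Each line is adjacent to eight others, which it meets at eight distinct points: on $L^1_{a,b}$ these are given by $(z_1/z_3)^8=1$. The pairs $(a-b,a+b)$ run through all pairs of even residues which differ modulo $4$, and it follows that the adjacency graph is connected. We fix a line $L_0$ and let $\Sigma$ be its eight points of adjacency.

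\begin{lemma}\label{lem:pol}
There are a surjection $\xi_0:\Lambda\to\ZZ$, vanishing on $H$ and on no line, and classes $H_p\in\ker(\xi_0)$ for $p\gg0$, such that $H_p^2=2p-2$ and
\[
\|H_p-a_pH\|=O(\sqrt{a_p}),\quad\text{with } a_p\to\infty .
\]
The classes $H_p$ are ample and primitive over any field of characteristic different from $2$.
\end{lemma}

\begin{proof}
The twelve lines $L^1_{a,a}$, $L^2_{a+2,a}$, $L^3_{a,a}$ are pairwise disjoint. Call eleven of them $M_1,M_2,M_3$ and $N_j,N_j'$, for $j=1,\dots,4$. Set $M=M_1+M_2-M_3$.

No line $L$ has the form $aH+bM+\sum c_j(N_j-N_j')$ with rational coefficients. Otherwise $2a=L\cdot(N_1+N_1')$ is an integer, so $b=1-4a$ is odd. But $4b=L\cdot(M_3-M_1)$ has absolute value at most $3$. Hence we may choose $\xi_0$ vanishing on $H$, $M$ and the $N_j-N_j'$, and on no line.

Let $a=a_p$ be the least positive integer with $a\equiv p$ modulo $2$ and $2a^2+a-2\geqslant p$. Write $(2a^2+a-2-p)/2$, which is $O(a)$, as a sum of four squares $c_j^2$. Then
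\[
H_p:=aH+M+\sum c_j(N_j-N_j')
\]
has square $4a^2+2a-6-4\sum c_j^2=2p-2$. It is primitive, since $H_p\cdot H=4a+1$ and $H_p\cdot(M_3-M_1)=4$. It is ample for $p\gg0$, since $H-L$ and $2H+L$ are nef for every line $L$.
\end{proof}

We fix this $\xi_0$ and set $\Lambda_0:=\ker(\xi_0)$, $H_3:=H$ and $a_3:=1$.

\subsection{Technical lemmas}
We choose in turn the pair $(h,\lambda)$, the prime $\ell$ and the classes $\gamma_i$.

\begin{lemma}\label{lem:form}
Let $C$ be a smooth, complex curve of genus $g\geqslant2$ and let $U\subseteq H^0(\omega_C^{\otimes2})$ have dimension at least $g$. Let $h:C\to L_0$ be a simply ramified cover of degree $e=3g$, \'etale over $\Sigma$. Then a very general $\lambda=\varphi\,dx\in H^0(h^*\omega_{L_0}(\Sigma))$ has irrational residues, satisfies \eqref{eq:c1}, and makes the pairing
\begin{equation}\label{eq:pairing}
U\times H^0(\omega_C)\to\CC,\qquad(q,\alpha)\mapsto\sum_{y\in P}\Res_y\frac{q\,\alpha}{dx\,d\varphi}
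\end{equation}
of rank $g$. Over any field, the last two properties imply $\dim(\A_Z)=\dim(U)-g+1$.
\end{lemma}

\begin{proof}
The line bundle $h^*\omega_{L_0}(\Sigma)$ has degree $18g$. It is very ample, whence the assertions on the residues. Since $\deg(P)=8g-2$, its sections restrict surjectively to $2P$, so the values of $d\varphi$ on $P$ are general. In local trivializations, \eqref{eq:pairing} thus reads $\sum c_y\,q(y)\alpha(y)$ with general coefficients $c_y$.

Choose $y_1,\dots,y_g\in P$ inductively as follows: take non--zero $q_j\in U$ and $\alpha_j\in H^0(\omega_C)$ vanishing at $y_1,\dots,y_{j-1}$, and let $y_j$ avoid the $6g-6$ zeros of $q_j\alpha_j$. These points impose independent conditions on both spaces. So the pairing has rank $g$ when $c_y\neq0$ exactly at these points, and hence for general $c_y$.

The polar part of $q/(dx\,d\varphi)$ along $P$ determines $q$, as $\deg(P)>4g-4$. It is the polar part of a function with no other poles if and only if $q$ pairs to zero with $H^0(\omega_C)$, and that function is unique up to a constant. This gives the last assertion.
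\end{proof}

The next lemma is Cassels' embedding theorem \cite{Ca}, with a bound on the prime.

\begin{lemma}\label{lem:cassels}
Let $R\subset\CC$ be a finitely generated ring. For every $m\geqslant1$ there are a prime $\ell\nmid m$, with $\ell=O(\log 2m)$, and an embedding $R\hookrightarrow\ZZ_\ell$.
\end{lemma}

\begin{proof}
After inverting an element, $R$ is \'etale over a polynomial ring $\ZZ[t_1,\dots,t_d]$. Choose a homomorphism from $R$ to a number field. For almost all primes $\ell$ which split completely in this field, we get a homomorphism $R\to\mathbb F_\ell$. Lift the images of the $t_j$ to algebraically independent elements of $\ZZ_\ell$. Hensel's lemma gives $R\to\ZZ_\ell$, which is injective because $R$ is a domain algebraic over $\ZZ[t_1,\dots,t_d]$. The primes in question have positive density, so the product of those below $N$ grows exponentially with $N$. This gives the bound.
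\end{proof}

\begin{lemma}\label{lem:classes}
Suppose that Assumption \ref{ass} holds for the Fermat quartic, that $\lambda$ satisfies \eqref{eq:c1}, and that $\dim(\A_Z)\leqslant20$. Let $c>|\xi_0(L_0)|$ be an integer such that each $r_i-\xi_0(L_0)/8\in k$ is represented by an integer $\rho_i\in[c,\ell-c]$. Let $\beta\in\Lambda_0$ be not divisible by $\ell$. Then there are $\gamma_1,\dots,\gamma_n\in\Lambda$, with sum $\beta-eL_0$, which satisfy \eqref{eq:c2}, \eqref{eq:c4} and
\[
c\leqslant|\xi_0(\gamma_i)|\leqslant\ell-c,\qquad\|\gamma_i-\beta/n\|=O(\ell),
\]
where the implied constant depends only on $n$.
\end{lemma}

\begin{proof}
Since $\sum r_i=0$, we have $\sum\rho_i+e\xi_0(L_0)=d\ell$ for an integer $d$, and $0<d<n$ by the choice of $c$. Set $\sigma_i=\rho_i-\ell$ for $i\leqslant d$ and $\sigma_i=\rho_i$ for $i>d$, so that $\sum\sigma_i=\xi_0(\beta-eL_0)$. Fix $\gamma_0$ with $\xi_0(\gamma_0)=1$. Choosing elements $\delta_i\in\Lambda_0$ at bounded distance from $\beta/n$ and with the right sum, we get classes $\gamma_i=\sigma_i\gamma_0+\delta_i$ with all the required properties, except perhaps \eqref{eq:c4}.

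By \eqref{eq:c2}, $G_k$ takes values in the $19$--dimensional space $\Lambda_0\otimes k$. If we add to the $\gamma_i$ elements $\delta_i'\in\Lambda_0$ with sum zero, $G_k$ changes by $A\mapsto\sum A(x_i)\delta_i'$. A non--constant $A\in\A_k$ is not constant on the $x_i$, since $n>\deg(P)$. So the change can be any linear map $\A_Z/k\to\Lambda_0\otimes k$, and it can be achieved with $\|\delta_i'\|=O(\ell)$. As $G_k(1)=\beta\neq0$, we can arrange that $G_k$ has maximal rank on $\A_Z$.

If $\dim(\A_Z)\leqslant19$ we are done. Otherwise the kernel is spanned by the non--constant reduction of some $A\in\A$. There are $j\leqslant d<i$ with $A(x_i)\not\equiv A(x_j)$ modulo $\ell$. Replacing $\gamma_i$ and $\gamma_j$ by $\gamma_i-\ell\gamma_0$ and $\gamma_j+\ell\gamma_0$ preserves $G_k$ and all the other requirements, and adds $\ell(A(x_j)-A(x_i))$ to $\xi_0(G(A))$. So \eqref{eq:c4} holds either before or after this replacement.
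\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
It remains to realize the classes $\gamma_i$ by tails. This is done by the next result, which is proved in \S\ref{S:tails}.

\begin{prop}\label{prop:tails}
There is an integer $c>|\xi_0(L_0)|$ with the following property. Let $t\in\Sigma$ and $\gamma\in\Lambda$. Assume that $|\xi_0(\gamma)|\geqslant c$ and that $\|\gamma-aH\|\leqslant a/c$ for some real number $a\geqslant c$. Then there are twin tails at $t$ of class $\gamma$, defined over $\ZZ[\zeta,1/2]$, all of whose branches $B$ satisfy
\[
0<|\xi_0(B)|<|\xi_0(\gamma)|+c .
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $c$ be as in Proposition \ref{prop:tails}. Choose $p_0$ so that, for $p\geqslant p_0$, Lemma \ref{lem:pol} applies and $\|H_p-a_pH\|\leqslant a_p/2c$. This inequality also holds for $p=3$.

We may assume that $\dim(Z)=\max\{0,2g-22\}$. Passing to level structures and shrinking, we may replace $Z$ by a smooth variety carrying a family of curves with injective Kodaira--Spencer map. Let $C$ be a member and $U$ the annihilator of the tangent space of $Z$. Then $\dim(U)=3g-3-\dim(Z)\geqslant g$. Choose $h$ and $\lambda$ as in Lemma \ref{lem:form}; a general pencil in a linear system of degree $3g$ provides $h$.

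All these data are defined over a finitely generated ring $R\subset\CC$ containing $\zeta$. We invert in $R$ the number $2$, the discriminant of $\Lambda$ and the elements $r_i-\xi_0(L_0)/8-j$, for integers $|j|<c$. Inverting finitely many more elements, we ensure that Assumption \ref{ass}, condition \eqref{eq:c1} and the rank of \eqref{eq:pairing} persist under every homomorphism $R\to\ZZ_\ell$ and reduction modulo $\ell$. Then
\[
\dim(\A_Z)=2g-2-\dim(Z)\leqslant20 .
\]

Given $(p,m)$, choose $\ell\nmid m$ and $R\hookrightarrow\ZZ_\ell$ by Lemma \ref{lem:cassels}, and apply Lemma \ref{lem:classes} to $\beta=mH_p$. Setting $a=ma_p/n$, we get
\[
\|\gamma_i-aH\|\leqslant a/2c+O(\log2m),
\]
with a constant independent of $p$ and $m$. Hence Proposition \ref{prop:tails} applies to all the $\gamma_i$, for all but finitely many $(p,m)$. The branches of the resulting twin tails satisfy $0<|\xi_0(B)|<\ell$, which gives \eqref{eq:c3}.

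Proposition \ref{prop:lift} now yields the required surface and curve over $\QQ_\ell$. For $p=3$ the surface is a smooth quartic, since $H$ is very ample on $X_k$ and has no higher cohomology. To conclude, extend the inclusion $R\subset\CC$ to an embedding $\QQ_\ell\hookrightarrow\CC$.
\end{proof}

\section{Proof of Proposition \ref{prop:tails}}\label{S:tails}

The argument applies equally to $-\xi_0$, so we may assume that $\xi_0(\gamma)>0$. We call $\xi_0(B)$ the \emph{value} of $B$.

Let $L_t$ be the line adjacent to $L_0$ at $t$. The adjacency graph of \S\ref{ss:lines} is connected and $8$--regular, so it has an Euler circuit, which visits each line four times. We orient the circuit so that it passes from $L_0$ to $L_t$ and cut it at this edge. We obtain a chain of $192$ lines, from $L_t$ to $L_0$, of class $48H$. We call it a \emph{block}. Distinct edges at a line correspond to distinct points, so blocks can be concatenated into a tail at $t$.

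For each line $L$, fix an adjacent line and one of the visits of the circuit to it which do not use the edge to $L$. A copy of $L$ can be attached to the corresponding component of a block; we call it a \emph{leaf}. Any set of distinct lines can be attached simultaneously in this way. Set
\[
c_1:=5\sum_L|\xi_0(L)| .
\]
Any union of components of a block with leaves has value in $[-c_1,c_1]$. Our tails consist of three consecutive parts.

\medskip
\noindent\emph{The end.} A block carrying all the leaves $L$ with $\xi_0(L)>0$ has positive value. Repeat it indefinitely, and stop at the first component of the chain at which the total value, leaves included, exceeds $3c_1$. We obtain a tree $E$ with $\xi_0(E)>3c_1$. Every shorter initial piece has smaller value, so all the branches of $E$ have positive value. We take $c$ larger than all these values.

\medskip
\noindent\emph{The beginning.} Let $L'$ be a line adjacent to $L_t$, other than $L_0$ and the second line of a block. Take two blocks without leaves, and attach $L'$ to the first component of either the first or the second of them. These two choices will give the twins.

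\medskip
\noindent\emph{The middle.} Set $\gamma':=\gamma-96H-L'-E$ and $N:=2\lfloor a/108\rfloor$. Then
\[
\|\gamma'-54NH\|\leqslant a/c+O(1).
\]
The lines generate $\Lambda$. So if $c$ is large enough, we can write $\gamma'-54NH=\sum d_LL$ with integers $|d_L|\leqslant N/2$. Since the sum of all lines is $12H$, we get
\[
\gamma'=48NH+\sum_Ln_LL,\qquad\text{with}\quad n_L:=N/2+d_L\in[0,N].
\]
Take $N$ blocks, and attach the leaf $L$ to the $j$--th of them if and only if $\lfloor jn_L/N\rfloor>\lfloor(j-1)n_L/N\rfloor$. The resulting tree has class $\gamma'$.

\medskip
Joining the beginning, the middle and the end, we obtain twin tails of class $\gamma$. The branches contained in $E$ satisfy the required inequalities. So do the leaves, because $\xi_0$ vanishes on no line. The part of a tail which follows the $j$--th middle block, for $0\leqslant j\leqslant N$, has value
\[
\xi_0(E)+\sum_L\big(n_L-\lfloor jn_L/N\rfloor\big)\xi_0(L).
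\]
This is within $c_1$ of a convex combination of $\xi_0(E)$ and $\xi_0(\gamma)-\xi_0(L')$. It follows that every remaining branch has value within $3c_1$ of the interval $[\xi_0(E),\xi_0(\gamma)]$. Since $3c_1<\xi_0(E)<c$, this value is positive and less than $\xi_0(\gamma)+c$. \qed

\end{document}
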